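\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eh}{\operatorname{e}}
\newcommand{\ehk}{\eh_{\mathrm{HK}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nvol}{\widehat{\vol}}
\newcommand{\RV}{\operatorname{RV}}
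\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\spc}{\operatorname{sp}}

\begin{document}

\title{The second term in Lech's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an isolated singularity $(R,\m)$ of dimension $d$, the asymptotic Lech inequality states that $\eh(I)\le(1+\varepsilon)d!\,\ell(R/I)$ for ideals of large colength. We determine the optimal second term when $R$ is $\Q$-Gorenstein of characteristic zero. It has order $\eh(I)^{1-1/d}$, and its sign detects terminal and canonical singularities. In particular, $\varepsilon$ can be dropped when $R$ is terminal. For the version with one extra variable that arises in Mumford's stability theory, the coefficient is given by Li's normalized volume if $R$ is klt, and by the volume of Boucksom--de Fernex--Favre otherwise.

The main technical result says that, in large characteristic, a nearly extremal ideal is numerically close to a power of an ideal of bounded colength. We also show that $F$-pure complete intersections of characteristic two are semistable.
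\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and preliminaries}

The multiplicity of an ideal is bounded in terms of its colength by a theorem of Lech \cite{Lech}.

\begin{theorem}[Lech's inequality]
If $(R,\m)$ is a Noetherian local ring of dimension $d$, then $\eh(I)\le d!\eh(R)\ell(R/I)$ for every $\m$-primary ideal $I$.
\end{theorem}

Mumford \cite{Mumford} called $R$ \emph{semistable} if the inequality holds in $R[[T]]$ without the factor $\eh(R)$. He showed that the local rings of asymptotically Chow semistable varieties have this property. Huneke, Ma, Quy and Smirnov \cite{HMQS} conjectured that for an isolated singularity the factor can be replaced by $1+\varepsilon$ once $\ell(R/I)$ is large. They proved this in characteristic $p>0$ for perfect residue fields, and Chen and Liu \cite{ChenLiu} recently proved it in all characteristics.

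To first order, then, all isolated singularities behave like regular rings. This leaves open whether $\varepsilon$ is needed, which is the issue in Mumford's condition, and how the singularity affects the error. In this paper we compute the next term.

For real $t>0$, let $I_t$ be the ideal of all $f$ such that $v(f)\ge tv(I)$ for every Rees valuation $v$ of $I$. We consider the colength and an averaged colength,
\[
\ell_0(I)=\ell(R/I),\qquad \ell_1(I)=(d+1)\int_0^1\ell(R/I_t)\,dt .
\]
The second comes from Mumford's condition. For sufficiently divisible $L$, the ideal $\overline{(I,T^L)}\subset R[[T]]$ has multiplicity $L\eh(I)$ and colength $L\ell_1(I)/(d+1)$, so Mumford's inequality for it reads $\eh(I)\le d!\,\ell_1(I)$. For $i=0,1$ we set
\[
\kappa_i(R)=\lim_{N\to\infty}\ \inf_{\substack{\sqrt I=\m\\ \ell(R/I)>N}}\ \frac{d!\,\ell_i(I)-\eh(I)}{\eh(I)^{1-1/d}} .
\]

Our main result identifies these numbers with birational invariants. Here $\operatorname{ct}$ is the canonical threshold and $\nvol$ is the normalized volume of Li \cite{Li}. The numbers $\vol_0$ and $\vol_1$ are the growth rates of the local plurigenera and log plurigenera, and $\vol_1$ is the volume of Wahl \cite{Wahl} and Boucksom--de Fernex--Favre \cite{BdFF}. See \S\ref{sub.vol} for definitions.

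\begin{thmA}
Let $(R,\m)$ be a normal $\Q$-Gorenstein isolated singularity of dimension $d\ge2$ over an algebraically closed field of characteristic zero. Then
\begin{align*}
\kappa_0(R)&=\frac d2\cdot
\begin{cases}
\inf_{\sqrt{\fb}=\m}\operatorname{ct}(\fb)\eh(\fb)^{1/d}&\text{if $R$ is canonical,}\\
-\vol_0(R)^{1/d}&\text{otherwise,}
\end{cases}\\
\kappa_1(R)&=\frac{d+1}2\cdot
\begin{cases}
\nvol(R)^{1/d}&\text{if $R$ is klt,}\\
-\vol_1(R)^{1/d}&\text{otherwise.}
\end{cases}
\end{align*}
\end{thmA}

Thus the normalized volume and the volume of \cite{BdFF} are the positive and negative parts of one invariant, whose definition does not involve the canonical divisor. The four basic classes of singularities in the minimal model program can also be read off from Lech's inequality.

\begin{corollary}\label{cor.signs}
Let $R$ be as in Theorem A.
\begin{enumerate}
\item $R$ is terminal if and only if $\kappa_0(R)>0$, and canonical if and only if $\kappa_0(R)\ge0$.
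\item $R$ is klt if and only if $\kappa_1(R)>0$, and log canonical if and only if $\kappa_1(R)\ge0$.
\item If $R$ is terminal, then there is $N$ such that $\eh(I)<d!\,\ell(R/I)$ for every $\m$-primary ideal $I$ with $\ell(R/I)>N$.
\end{enumerate}
\end{corollary}

In (3) the bound on the colength is necessary, and terminal cannot be weakened to canonical (Example~\ref{ex}).

The closest earlier work is that of Ma and Smirnov \cite{MaSmirnov}. For $R$ as above, they show that semistability implies log canonical, and that $R$ is canonical if $\eh(I)\le d!\,\ell(R/I)$ for all $I$. They test these inequalities on the rational powers of one ideal supplied by the minimal model program, and our upper bound for $\kappa_i$ follows their method. They also express the hope of relating stability of local rings to K-stability. The formula for $\kappa_1$ gives such a relation. Blum and Liu \cite{BlumLiu} had earlier described $\nvol$ using colengths together with log canonical thresholds.

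The main content of Theorem A is the lower bound, which concerns ideals of arbitrary shape. It rests on the following description of nearly extremal ideals. We write $\eh(\fb\mid I)$ for the mixed multiplicity $\eh(\fb^{[1]},I^{[d-1]})$.

\begin{thmB}[Theorem~\ref{thm.approx}]
Let $(R,\m)$ be a normal isolated singularity of dimension $d\ge2$ over an algebraically closed field of characteristic $p\ge2(d+1)!$, whose Jacobian ideal contains $\m^h$. Given $M,\varepsilon>0$, there is $B=B(d,\eh(R),h,M,\varepsilon)$ with the following property. If $I$ is $\m$-primary of sufficiently large colength and
\[
d!\,\ell(R/I)\le\eh(I)+M\eh(I)^{1-1/d},
\]
then some $\m$-primary ideal $\fb\supseteq\m^B$ satisfies
$\eh(\fb\mid I)\ge(1-\varepsilon)\eh(\fb)^{1/d}\eh(I)^{1-1/d}$.
\end{thmB}

The conclusion is near-equality in Teissier's inequality, where equality means that $I$ and $\fb$ have powers with the same integral closure. Theorem B allows us to work on resolutions from a bounded family. On these, the determinant of $F_*\cO_Y$ produces the discrepancies.

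Theorem A concerns deep ideals, and it does not decide Mumford's inequality in the borderline case $\kappa_1=0$. For one class of rings a short separate argument treats all ideals.

\begin{thmC}
Every $F$-pure complete intersection local ring of characteristic $2$ is semistable.
\end{thmC}

Semistability was known for normal crossings and for most semi-log canonical surface hypersurfaces \cite{MaSmirnov}. We do not know whether Theorem C holds in other characteristics.

\subsection{Multiplicities and real powers}
Until Section 6, $(R,\m)$ is the local ring at a closed point of a normal variety of dimension $d\ge2$ over an algebraically closed field $k$, and $X=\Spec R$ is regular away from $\m$. A \emph{valuation} is a divisorial valuation centered at $\m$, with value group $\mathbb Z$. \emph{Primary} means $\m$-primary. We put $\lambda(I)=\eh(I)^{1/d}$, and give the unit ideal multiplicity zero.

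The Rees valuations $v\in\RV(I)$ of a primary ideal $I$ correspond to the exceptional prime divisors $E_v$ on its normalized blow-up $W$. Let $d_v(I)\ge1$ be the degree of $I\cO_W$ on $E_v$. We use the degree formula of Rees \cite{Rees} and the inequalities of Teissier and Rees--Sharp \cite[\S17.7]{HS}:
\begin{gather}
\eh(\fa\mid I)=\sum_{v\in\RV(I)}d_v(I)\,v(\fa),\label{eq.degree}\\
\eh(\fa^{[j]},I^{[d-j]})\le\lambda(\fa)^j\lambda(I)^{d-j},\qquad \lambda(\fa I)\le\lambda(\fa)+\lambda(I).\label{eq.teissier}
\end{gather}

Let $J_1,\dots,J_d$ be primary ideals that become invertible on a proper birational model $W$. Suppose that $x_j\in J_j$, viewed as sections of $J_j\cO_W$, have no common zero over $\m$. General elements have this property. Then the $x_j$ form a joint reduction, so their multiplicity is $\eh(J_1,\dots,J_d)$ \cite[Theorem 17.4.9]{HS}. Since $R$ is generalized Cohen--Macaulay, there is a constant $c_R$ \cite{CST} such that
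\begin{equation}\label{eq.joint}
\ell(R/(x_1,\dots,x_d))\le\eh(J_1,\dots,J_d)+c_R .
\end{equation}
Together with Lech's inequality, this shows that $\ell(R/I)\to\infty$ if and only if $\eh(I)\to\infty$.

A \emph{real ideal} is a formal power $I=J^c$ with $J$ primary and $c>0$ real. We set
\[
v(I)=cv(J),\quad \RV(I)=\RV(J),\quad d_v(I)=c^{d-1}d_v(J),\quad \eh(I)=c^d\eh(J),
\]
and $I_t=J_{ct}$. We define $\eh(\fa\mid I)$ by \eqref{eq.degree}. It is still at most $\lambda(\fa)\lambda(I)^{d-1}$, and taking $\fa=I_1$ gives $\lambda(I_1)\ge\lambda(I)$. Each $I_t$ is an integrally closed primary ideal, and $I_1=\overline I$ when $I$ is an ordinary ideal. Put
\[
\delta(I)=\delta_0(I)=d!\,\ell(R/I_1)-\eh(I),\qquad \delta_1(I)=(d+1)\int_0^1\delta(I^t)\,dt .
\]
Then $\kappa_i(R)$ is the lower limit of $\delta_i(I)/\lambda(I)^{d-1}$ over primary ideals with $\lambda(I)\to\infty$. For $M>0$, we call a real ideal $I$ \emph{$M$-extremal} if $\delta(I)\le M\lambda(I)^{d-1}$.

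\subsection{Discrepancies and volumes}\label{sub.vol}
Suppose that $mK_X$ is Cartier. A \emph{log resolution} is a projective birational morphism $Y\to X$, with $Y$ regular, which is an isomorphism away from $\m$ and whose reduced closed fiber $E$ is a simple normal crossing divisor. It is a log resolution of $\fb$ if $\fb\cO_Y=\cO_Y(-Z)$ is invertible. For a $\Q$-divisor $D$ supported on $E$ we write
\[
(D\mid I)=\sum_{v\in\RV(I)}d_v(I)\,v(D).
\]
In particular $(Z\mid I)=\eh(\fb\mid I)$.

Now let the characteristic be zero, let $a_v$ be the discrepancy of $v$, and let $i\in\{0,1\}$. The condition $a_v+i\ge0$ for all $v$ means canonical for $i=0$ and log canonical for $i=1$. We refer to it as \emph{$i$-canonical}. The strict inequalities define terminal and klt singularities.

If $R$ is $i$-canonical, put $c_i(\fb)=\inf_v(a_v+i)/v(\fb)$, so that $c_0=\operatorname{ct}$ and $c_1=\operatorname{lct}$. On a log resolution of $\fb$, this is the largest $c$ with $K_{Y/X}+iE\ge cZ$. In this case we set
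\[
\nu_i(R)=\inf_{\fb\text{ primary}}c_i(\fb)\lambda(\fb).
\]
If $R$ is klt, then $\nu_1(R)^d=\nvol(R)$ by \cite[Theorem 27]{Liu}, and this is positive by \cite{Li}. If $R$ is log canonical but not klt, then $\nu_1(R)=0$.

For $n$ divisible by $m$, the ideal $\fc_n=H^0(Y,n(K_{Y/X}+iE))$ does not depend on $Y$. Define
\[
\vol_i(R)=\lim_n\eh(\fc_n)/n^d=\inf_n\eh(\fc_n)/n^d .
\]
See \cite{Fulger}, where $\vol_0$ is called $\vol_\gamma$, for the comparison with plurigenera and with \cite{BdFF}. By Izumi's theorem, $\vol_i(R)>0$ exactly when $R$ is not $i$-canonical. In that case we set $\nu_i(R)=-\vol_i(R)^{1/d}$. Theorem A then says that
\[
\kappa_i(R)=\tfrac{d+i}2\,\nu_i(R)\qquad(i=0,1).
\]

\section{A first error term in characteristic $p>0$}

In Sections 2--4 the characteristic is $p>0$, $q$ denotes a power of $p$, and $h\ge1$ is such that the Jacobian ideal contains $\m^h$. Put
\[
C_0=d!\,h\eh(R)^{1+1/d}.
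\]
This constant will not change when we vary $p$. The constants implied in $O(\cdot)$ may depend on $R$.

We first make the Lipman--Sathaye argument of \cite[Section 4]{HMQS} quantitative.

\begin{lemma}\label{lem.LS}
Given finitely many valuations, there is $0\neq c\in R$ with $v(c)\le hv(\m)$ for each of them, such that for every $q$ there is a free submodule $N_q\subseteq R^{1/q}$ of rank $q^d$ containing $cR^{1/q}$.
\end{lemma}

\begin{proof}
Write $R$ as a localization of a normal affine domain $\cR$. Let $A\subseteq\cR$ be generated by $d$ general linear forms, so that $\cR$ is finite and generically \'etale over $A$. Then $A^{1/q}[\cR]\cong A^{1/q}\otimes_A\cR$ is free of rank $q^d$ over $\cR$, and its normalization is $\cR^{1/q}$. By the Lipman--Sathaye theorem \cite[Theorem 2]{LS}, the Jacobian ideal $J_{\cR/A}$ multiplies $\cR^{1/q}$ into $A^{1/q}[\cR]$.

For each choice of rows of the Jacobian matrix of $\cR$, the corresponding generator of $J_{\cR/A}$ is a linear combination of all maximal minors in those rows. Its coefficients are the Pl\"ucker coordinates of the projection, which are linearly independent functions. For a general projection, therefore, each of the given valuations takes the same value on $J_{\cR/A}$ as on the full Jacobian ideal. A general $c\in J_{\cR/A}$ works.
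\end{proof}

\begin{proposition}\label{prop.crude}
\begin{enumerate}
\item If $I$ is primary and integrally closed, then
\[
d!\ehk(I)\le d!\,\ell(R/I)+C_0\lambda(I)^{d-1}+O(1).
\]
\item Every real ideal satisfies $\delta(I)\ge-C_0\lambda(I)^{d-1}-O(1)$.
\item If $I$ is $M$-extremal, then $\lambda(I_1)\le\lambda(I)+M+O(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose $c$ as in Lemma~\ref{lem.LS} for $\RV(I)$. The module $R^{1/q}/N_q$ is killed by $c$ and generated by $\ell(R/\m^{[q]})$ elements. Hence
\[
\ell(R/I^{[q]})\le q^d\ell(R/I)+\ell(R/\m^{[q]})\,\ell(R/(I,c)).
\]
For a general $z\in\m$ we have $I:c\subseteq I:z^h$, as one checks on $\RV(I)$. Since $\ell(R/(I,c))=\ell((I:c)/I)$, and likewise for $z^h$, \eqref{eq.joint} gives
\[
\ell(R/(I,c))\le\ell(R/(I,z^h))\le h\,\ell(R/(I,z))\le h\bigl(\lambda(\m)\lambda(I)^{d-1}+c_R\bigr).
\]
Now divide by $q^d$, let $q\to\infty$, and use $\ehk(R)\le\eh(R)$.

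(2), (3) Let $\Lambda=\lambda(I_1)\ge\lambda(I)$. By (1) and the inequality $\eh\le d!\ehk$,
\[
d!\,\ell(R/I_1)\ge\Lambda^d-C_0\Lambda^{d-1}-O(1).
\]
The function $s^d-C_0s^{d-1}$ is increasing for $s\ge C_0$, which gives (2). For (3), use $\Lambda^d-\lambda(I)^d\ge(\Lambda-\lambda(I))\Lambda^{d-1}$.
\end{proof}

It is shown in \cite[Section 3]{HMQS} that $(I:\fa)/I$ is small compared with $R/I$. For extremal ideals we can compute its length asymptotically.

\begin{proposition}\label{prop.colon}
Fix $M$ and $\tau$. Let $I$ be an $M$-extremal real ideal, let $\lambda=\lambda(I)$, and let $\fa\supseteq\m^\tau$ be primary. Then, uniformly as $\lambda\to\infty$,
\[
d!\,\ell((I_1:\fa)/I_1)=d\eh(\fa\mid I)+o(\lambda^{d-1}).
\]
If moreover $\delta_1(I)\le M\lambda^{d-1}$, then
\[
d!\int_0^1\ell((I_t:\fa)/I_t)\,dt=\eh(\fa\mid I)+o(\lambda^{d-1}).
\]
\end{proposition}

\begin{proof}
Fix an integer $n\ge1$. We claim that for every real ideal $I$ and every $\Lambda\ge\lambda(I_1)$,
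\begin{equation}\label{eq.colon}
\bigl|d!\,\ell((I_1:\fa)/I_1)-d\eh(\fa\mid I)\bigr|\le\frac{\delta(I)+C_0\Lambda^{d-1}}n+O(\Lambda^{d-2}),
\end{equation}
where the implied constant depends only on $R$, $n$ and $\tau$. Granting this, take $\Lambda=\lambda(I_1)=\lambda+O(1)$. The first assertion follows because $n$ is arbitrary. For the second, apply \eqref{eq.colon} to $I^t$ with the same $\Lambda$ and integrate, using $\eh(\fa\mid I^t)=t^{d-1}\eh(\fa\mid I)$.

To prove the claim, set for $j\in\mathbb Z$
\[
H_j=\{f\in R: v(f)+jv(\fa)\ge v(I)\text{ for all }v\in\RV(I)\}.
\]
Then $H_0=I_1$. For $j\ge-n$ we have $H_j\supseteq\fa^nI_1$, and $\lambda(\fa^nI_1)\le\Lambda+O(1)$. Let $x,y\in\fa$ be general. Then $H_{j+1}=H_j:\fa=H_j:x$, so
\[
P_j:=\ell(H_{j+1}/H_j)=\ell(R/(H_j,x)).
\]
The submodule $(H_{j+1},x)/(H_j,x)$ of $R/(H_j,x)$ is killed by $y$. For $j\ge-n$, \eqref{eq.joint} and \eqref{eq.teissier} therefore give
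\[
0\le P_j-P_{j+1}\le\ell(R/(H_j,x,y))\le\ell(R/(\fa^nI_1,x,y))=O(\Lambda^{d-2}).
\]
It follows that $\ell(R/H_j)=\ell(R/I_1)-jP_0+O(\Lambda^{d-2})$ for $|j|\le n$.

On the other hand, by \eqref{eq.degree}, \eqref{eq.teissier} and the inequality of means,
\[
\eh(I)-j\eh(\fa\mid I)\le\eh(H_j\mid I)\le\frac{\eh(H_j)+(d-1)\eh(I)}d .
\]
So $\eh(H_j)\ge\eh(I)-dj\eh(\fa\mid I)$, and Proposition~\ref{prop.crude}(2) yields
\[
d!\,\ell(R/H_j)\ge\eh(I)-dj\eh(\fa\mid I)-C_0\Lambda^{d-1}-O(\Lambda^{d-2}).
\]
This also holds if $H_j=R$. Comparing the two estimates for $\ell(R/H_j)$, we get
\[
j\bigl(d!P_0-d\eh(\fa\mid I)\bigr)\le\delta(I)+C_0\Lambda^{d-1}+O(\Lambda^{d-2}).
\]
The cases $j=\pm n$ give \eqref{eq.colon}.
\end{proof}

\section{Comparison between colength and discrepancies}

In this section $mK_X$ is Cartier and $Y\to X$ is a log resolution. We bound $\delta_i(I)$ from below in terms of $K_{Y/X}+iE$. The strategy is to approximate a sum of copies of $R^{1/p}$ by a free module adapted to $Y$, and to measure the cokernel by its determinant.

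We say that $Y$ has \emph{size at most $\tau$} if $E$ has at most $\tau$ components and there is a divisor $A$ with
\[
E\le A\le\tau E,\qquad -A\le K_{Y/X}\le A,
\]
such that $\cO_Y(-A)$ and all the sheaves $F_*\cO_Y(-D)\otimes\cO_Y(-A)$ with $0\le D\le(p-1)E$ are globally generated. We fix such $Y$ and $A$. All estimates below are uniform in $Y$ once $R$ and $\tau$ are fixed.

Let $n$ be the number of components of $E$, and put
\[
u=mp^{n+1},\qquad r=up^d,\qquad \cV=(F_*\cO_Y)^{\oplus u}.
\]
The powers of the diagonal ideal filter $F^*F_*\cO_Y$, and the associated graded algebra is $\operatorname{Sym}\Omega_Y$ modulo $p$-th powers of $1$-forms. Hence $(\det F_*\cO_Y)^{p}\cong\omega_Y^{p^d(p-1)/2}$. We may thus fix an isomorphism
\[
\det\bigl(\cV(-A)\bigr)\cong\cO_Y(-G),\qquad G=r\Bigl(A-\frac{p-1}{2p}K_{Y/X}\Bigr).
\]

Choose divisors $D_1,\dots,D_r$ as follows. For $i=0$ they are all zero. For $i=1$ they run through the $p^n$ divisors $0\le D\le(p-1)E$, each taken $r/p^n$ times. Put
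\[
\fa_j=H^0(Y,\cO_Y(-pA-D_j)),\qquad \fd=H^0(Y,\cO_Y(-G)).
\]
These are primary ideals that generate the corresponding line bundles, and they contain a power of $\m$ that depends only on $R$ and $\tau$. The average of the $D_j$ is $i\frac{p-1}2E$, so
\begin{equation}\label{eq.average}
\frac1r\Bigl(\frac1p\sum_{j=1}^r\eh(\fa_j\mid I)-\eh(\fd\mid I)\Bigr)=\frac{p-1}{2p}\,(K_{Y/X}+iE\mid I).
\end{equation}
For a real ideal $I$ and $s\ge0$, we write
\[
(I:\fa^s)=\{f\in R: v(f)+sv(\fa)\ge v(I)\text{ for all }v\in\RV(I)\}.
\]

\begin{lemma}\label{lem.cramer}
For every real ideal $I$,
\[
u\,\ell(R/I_p)\le\sum_{j=1}^r\ell\bigl(R/(I:\fa_j^{1/p})\bigr)+\ell((I_1:\fd)/I_1)+O(\lambda(I_1)^{d-2}).
\]
\end{lemma}

\begin{proof}
Put $D_0=0$ and $\cV_j=(F_*\cO_Y(-D_j))^{\oplus u}\otimes\cO_Y(-A)$ for $0\le j\le r$. These are globally generated subsheaves of $\cV_0=\cV(-A)$. Fix a closed point $z\in E$, and let $T_j$ be the image of $\cV_j$ in the fiber $T_0$ of $\cV_0$ at $z$.

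There is a basis of $T_0$ whose $j$-th vector lies in $T_j$. For $i=0$ this is clear. For $i=1$, take local coordinates in which $E$ is given by $y_1\cdots y_l=0$, and use the monomial basis $y^{\alpha/p}$, $\alpha\in\{0,\dots,p-1\}^d$, in each copy of $F_*\cO_Y$. Each pattern $(\alpha_1,\dots,\alpha_l)$ occurs $r/p^l$ times in this basis, and equally often as the list of coefficients of a $D_j$ at $z$. So the two lists can be matched.

The determinant is therefore a nonzero polynomial on $T_1\times\dots\times T_r$. It is multilinear, hence squarefree, so its zero locus is generically smooth. Its differential vanishes at every tuple of rank at most $r-2$, so these tuples have codimension at least two. It follows that the tuples in $T_0\times\dots\times T_r$ that do not span $T_0$ have codimension at least two.

Let $W_0$ be the closed fiber of the blow-up of $I_1\cO_Y$. It has dimension $d-1$. Take general sections $s_j$ from finite-dimensional spaces that generate the $\cV_j$, and let $x=\det(s_1,\dots,s_r)\in\fd$. By a dimension count, the following hold:
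\begin{itemize}
\item $v(x)=v(\fd)$ for all $v\in\RV(I)$;
\item $x$, as a section of $\cO_Y(-G)$, vanishes on a subset of $W_0$ of dimension at most $d-2$;
\item the maximal minors of $(s_0,\dots,s_r)$ have common zeros on a subset of $W_0$ of dimension at most $d-3$.
\end{itemize}
Let $y\in\fd$ be a general linear combination of these minors. Then $x$, $y$ and $d-2$ general elements of $I_1$ have no common zero on $W_0$. By \eqref{eq.joint} and \eqref{eq.teissier},
\[
\ell(R/(I_1,x,y))=O(\lambda(I_1)^{d-2}).
\]
Also $\ell(R/(I_1,x))=\ell((I_1:x)/I_1)=\ell((I_1:\fd)/I_1)$.

Let $P=H^0(Y,\cV)=(R^{1/p})^{\oplus u}$. The determinant of any $r$ elements of $P$ is a regular function on the punctured spectrum, so it lies in $R$. Cramer's rule gives
\[
xP\subseteq\sum_{j\ge1}Rs_j,\qquad yP\subseteq\sum_{j\ge0}Rs_j .
\]
Let $P'\subseteq P$ consist of the vectors whose entries are $p$-th roots of elements of $I_p$. Then $\ell(P/P')=u\,\ell(R/I_p)$ and $P'\supseteq I_1P$. The entries of $s_j$ are $p$-th roots of elements of $\fa_j$, so $P'\supseteq(I:\fa_j^{1/p})s_j$ for $j\ge1$.

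Now filter $P/P'$ by the images of $\sum_{j\ge1}Rs_j$ and $\sum_{j\ge0}Rs_j$. The first piece has length at most $\sum_j\ell(R/(I:\fa_j^{1/p}))$. The second is cyclic and killed by $(I_1,x)$. The third is killed by $(I_1,x,y)$ and has at most $u\,\ell(R/\m^{[p]})$ generators. Adding the three bounds proves the lemma.
\end{proof}

\begin{proposition}\label{prop.frob}
Fix $M$, $\tau$ and $i\in\{0,1\}$. Let $I$ be an $M$-extremal real ideal with $\delta_i(I)\le M\lambda^{d-1}$, where $\lambda=\lambda(I)$. Let $Y$ have size at most $\tau$. Then, uniformly as $\lambda\to\infty$,
\[
\delta_i(I)\ge\frac{d+i}2\Bigl(1-\frac1p\Bigr)(K_{Y/X}+iE\mid I)-\Bigl(\frac{2C_0}p+o(1)\Bigr)\lambda^{d-1}.
\]
\end{proposition}

\begin{proof}
Proposition~\ref{prop.crude}(2), applied to $I^{pt}$, gives for $0<t\le1$
\begin{equation}\label{eq.lower}
p^{-d}d!\,\ell(R/I_{pt})\ge t^d\eh(I)-\frac{C_0}p\lambda^{d-1}-O(1).
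\end{equation}

Let $i=0$. Then $(I:\fa_j^{1/p})=I_1:\fa$, where $\fa=H^0(Y,\cO_Y(-A))$, and $\eh(\fa\mid I)=\frac1p\eh(\fa_j\mid I)$. Multiply the inequality of Lemma~\ref{lem.cramer} by $d!/r$. By Proposition~\ref{prop.colon} and \eqref{eq.average},
\[
p^{-d}d!\,\ell(R/I_p)\le d!\,\ell(R/I_1)-d\,\frac{p-1}{2p}(K_{Y/X}\mid I)+o(\lambda^{d-1}).
\]
Together with \eqref{eq.lower} for $t=1$, this proves the assertion.

Let $i=1$. For a primary ideal $\fa$ and $0\le s\le1$, put
\[
\theta(s)=\int_0^1\ell(R/(I^t:\fa^s))\,dt,\qquad w_s(f)=\min_{v\in\RV(I)}\frac{v(f)+sv(\fa)}{v(I)} .
\]
For each $s$, the ideals $(I^t:\fa^s)=\{f:w_s(f)\ge t\}$ with $0<t\le1$ define a flag in $R/I_1$. Choose elements $f_l\in R$ that lift a basis adapted to both of the flags for $s=0$ and $s=1$. Then $\ell(R/(I^t:\fa^s))$ is at most the number of $l$ with $w_s(f_l)<t$. Hence
\[
\theta(s)\le\sum_l\max\{0,1-w_s(f_l)\},
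\]
with equality for $s=0,1$. The right side is convex in $s$, so
\[
\theta(1/p)\le\Bigl(1-\frac1p\Bigr)\theta(0)+\frac1p\theta(1)=\int_0^1\Bigl(\ell(R/I_t)-\frac1p\,\ell((I_t:\fa)/I_t)\Bigr)dt .
\]
Apply Lemma~\ref{lem.cramer} to $I^t$, integrate over $t$, and use this bound for each $\fa_j$. By Proposition~\ref{prop.colon} and \eqref{eq.average},
\[
\frac{d!}{p^d}\int_0^1\ell(R/I_{pt})\,dt\le d!\int_0^1\ell(R/I_t)\,dt-\frac{p-1}{2p}(K_{Y/X}+E\mid I)+o(\lambda^{d-1}).
\]
The error term in \eqref{eq.lower} is in fact $C_0(t\lambda)^{d-1}/p+O(1)$. So the left side is at least $\frac{\eh(I)}{d+1}-\frac{C_0}{pd}\lambda^{d-1}-O(1)$. Multiplying by $d+1\le2d$ finishes the proof.
\end{proof}

\section{Proof of Theorem B}

Hanes \cite{Hanes} bounded $\ehk(I)-\eh(I)/d!$ from below by showing that $I^{[q]}$ cannot fill the powers of $I$ slightly beyond the $q$-th. We carry out a version of his count at each Rees valuation separately. Put $N=(d+1)!$ and assume $p\ge2N$.

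We use Kneser's theorem for field extensions, which was proved without separability hypotheses by Bachoc, Serra and Z\'emor \cite{BSZ}. It states that nonzero finite-dimensional subspaces $S,T$ of a field extension $L/F$ satisfy
\[
\dim ST\ge\dim S+\dim T-\dim H,
\]
where $ST$ is the span of the products and $H$ is the subfield that stabilizes $ST$.

\begin{lemma}\label{lem.kneser}
Let $L/F$ be a finite purely inseparable extension in characteristic $p$, and let $U\subseteq L$ be an $F$-subspace with $\dim U\ge[L:F]/N$. Then the products of $2N$ elements of $U$ span $L$.
\end{lemma}

\begin{proof}
Let $U^{(j)}$ be the span of the products of $j$ elements of $U$. If $U^{(j+1)}\ne L$, then its stabilizer is a proper subfield, of dimension at most $[L:F]/p$. Kneser's theorem then gives $\dim U^{(j+1)}\ge\dim U^{(j)}+[L:F]/(2N)$. This cannot hold for all $1\le j<2N$.
\end{proof}

\begin{lemma}\label{lem.sections}
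Let $V$ be a projective variety of dimension $d-1$ over $k$, let $L$ be an ample globally generated line bundle of degree $\rho$, and let $\mathcal G$ be a torsion-free coherent sheaf of rank one. Let $q$ be sufficiently large and $n\le2q$. Then every $k(V)^q$-subspace $U$ of the generic stalk of $\mathcal G\otimes L^n$ satisfies
\[
\dim_k\bigl(H^0(\mathcal G\otimes L^n)\cap U\bigr)\le\binom{d+1}2\rho\,\dim_{k(V)^q}U .
\]
\end{lemma}

\begin{proof}
Choose a finite map $\pi\colon V\to\mathbb P^{d-1}$ with $\pi^*\cO(1)=L$, and an embedding $\pi_*\mathcal G\subseteq\cO(a)^{\oplus\rho}$. Let $q>a$. In affine coordinates $z=(z_1,\dots,z_{d-1})$, sections of $\mathcal G\otimes L^n$ become vectors of polynomials of degree less than $3q$. The space $U$ becomes a $k(z^q)$-subspace of $k(z)^{\oplus\rho}$ of dimension $\rho\dim U$.

Use the monomials with all exponents less than $q$ as a basis over $k(z^q)$. Some set of $\rho\dim U$ coordinates determines the elements of $U$. Each coordinate of a section is a polynomial of degree at most two in $z_1^q,\dots,z_{d-1}^q$, and these polynomials form a $k$-space of dimension $\binom{d+1}2$.
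\end{proof}

Let $v$ be a valuation with valuation ring $(\cO_v,\n)$ and residue field $k(v)$. Let $S_{v,q}=\cO_v^q\cdot R$ be the subring generated by $R$ and the $q$-th powers in $\cO_v$. It has full rank in the finite $\cO_v^q$-module $\cO_v$, so it contains a power of $\n$. Let $U_j$ be the image of $S_{v,q}\cap\n^j$ in $\n^j/\n^{j+1}$. After choosing a uniformizer, $U_j$ is a $k(v)^q$-subspace of $k(v)$, and $U_jU_l\subseteq U_{j+l}$. Note that $[k(v):k(v)^q]=q^{d-1}$.

Let $I$ be primary and $0<\sigma\le1$. We call $v\in\RV(I)$ \emph{$(q,\sigma)$-thin} if
\[
\dim U_j<q^{d-1}/N\qquad\text{for all }0\le j<\sigma qv(I).
\]

\begin{proposition}\label{prop.thin}
Let $\Sigma\subseteq\RV(I)$. Suppose that for infinitely many $q$, all members of $\Sigma$ are $(q,\sigma)$-thin. Then
\[
d!\ehk(I)-\eh(I)\ge\frac{d\sigma}2\sum_{v\in\Sigma}d_v(I)\,v(I).
\]
\end{proposition}

\begin{proof}
Denote the sum by $\mu$. In this proof $I$ is fixed and $q\to\infty$. Let $W$ be the normalized blow-up of $I$ and let $L=I\cO_W$. Let $Z'$ be the subscheme defined by the Weil divisor $\sum_{v\in\Sigma}v(I)E_v$. For $n\gg0$ the restriction map
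\[
\rho_n\colon\overline{I^n}=H^0(W,L^n)\longrightarrow H^0(Z',L^n)
\]
is surjective. It kills $\overline{I^{n+1}}$, and its target has length $\mu n^{d-1}/(d-1)!+O(n^{d-2})$.

Build up $Z'$ by adding one prime divisor at a time. This filters $\cO_{Z'}$ by torsion-free sheaves of rank one on the $E_v$, with $v(I)$ sheaves for each $v\in\Sigma$. After twisting by $L^n$, their generic stalks are $\n^l/\n^{l+1}$ for $nv(I)\le l<(n+1)v(I)$.

If $g$ generates $I\cO_v$, then $I^{[q]}\subseteq g^qS_{v,q}$. So the image of $I^{[q]}\cap\n^l$ in $\n^l/\n^{l+1}$ lies in $g^qU_{l-qv(I)}$. Suppose that $q\le n<q+\lfloor\sigma q\rfloor$. Then $0\le l-qv(I)<\sigma qv(I)$, so thinness and Lemma~\ref{lem.sections} give
\[
\ell\bigl(\rho_n(I^{[q]}\cap\overline{I^n})\bigr)\le\binom{d+1}2\frac{\mu q^{d-1}}N=\frac{\mu q^{d-1}}{2(d-1)!}.
\]
Consequently
\[
\ell\Bigl(\frac{\overline{I^n}+I^{[q]}}{\overline{I^{n+1}}+I^{[q]}}\Bigr)\ge\frac{\mu q^{d-1}}{2(d-1)!}-O(q^{d-2}).
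\]
Summing over these $n$ gives $\ell(\overline{I^q}/I^{[q]})\ge\frac{\sigma\mu q^d}{2(d-1)!}-O(q^{d-1})$. Multiply by $d!/q^d$ and let $q\to\infty$.
\end{proof}

We now prove Theorem B, in a form that allows real ideals. The ideal $\fb$ will be a Frobenius root, as in the construction of test ideals \cite{BMS}. It plays the part that multiplier ideals play in the approximation theorem of \cite{ELS}.

\begin{theorem}\label{thm.approx}
Assume $p\ge2(d+1)!$. Given $M,\varepsilon>0$, there is $B=B(d,\eh(R),h,M,\varepsilon)$ such that for every $M$-extremal real ideal $I$ with $\lambda(I)$ sufficiently large, some primary ideal $\fb\supseteq\m^B$ satisfies
\[
\eh(\fb\mid I)\ge(1-\varepsilon)\lambda(\fb)\lambda(I)^{d-1}.
\]
\end{theorem}

\begin{proof}
Put $\lambda=\lambda(I)$. The ideal $I_1$ is also $M$-extremal, and $\lambda(I_1)=\lambda+O(1)$. Applying Proposition~\ref{prop.colon} to both $I$ and $I_1$ shows that $\eh(\fb\mid I)=\eh(\fb\mid I_1)+o(\lambda^{d-1})$ for $\fb\supseteq\m^B$. After halving $\varepsilon$, we may therefore assume that $I$ is an ordinary integrally closed ideal.

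Let $M'=M+C_0+1$. By Proposition~\ref{prop.crude}(1), $d!\ehk(I)-\eh(I)\le M'\lambda^{d-1}$ for large $\lambda$. Fix $Q>\max\{2N,M'\}$, to be chosen at the end. Assume $\lambda\ge Q$, and put
\[
\sigma=Q/\lambda,\qquad s=Q^2/\lambda .
\]
Restrict $q$ to an infinite set on which the set $\Sigma$ of $(q,\sigma)$-thin Rees valuations is constant. Proposition~\ref{prop.thin} gives
\begin{equation}\label{eq.mass}
\sum_{v\in\Sigma}d_v(I)\,v(I)\le M'\eh(I)/Q .
\end{equation}
Each semigroup $v(R\setminus0)$ contains all large integers. Fix $q\ge\lambda$ in our set such that, for each $v\in\RV(I)$, this semigroup contains all integers $\ge q$.

Let $n=\lceil sq\rceil$, and let $\fb$ be the integral closure of the ideal generated by
\[
\phi(f^{1/q}),\qquad f\in I^n,\quad\phi\in\operatorname{Hom}_R(R^{1/q},R).
\]
Since $R$ is regular on the punctured spectrum, $\fb$ has finite colength.

Let $v\in\RV(I)\setminus\Sigma$. There is $j<\sigma qv(I)$ with $\dim U_j\ge q^{d-1}/N$, so $U_{2Nj}=k(v)$ by Lemma~\ref{lem.kneser}. Multiplying by elements of $R$, we get $U_l=k(v)$ for all $l\ge2Nj+q$. Since $S_{v,q}$ contains a power of $\n$, it contains every element of value at least $2N\sigma qv(I)+q$. Thus, for a uniformizer $\pi$,
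\[
I^n\subseteq\pi^{qa}S_{v,q},\qquad\text{where }a=\lfloor(s-2N\sigma)v(I)\rfloor-1 .
\]
Every $\phi$, extended to fraction fields, maps $S_{v,q}^{1/q}=\cO_v\cdot R^{1/q}$ into $\cO_v$. Therefore
\[
v(\fb)\ge a\ge(s-2N\sigma)v(I)-2 .
\]
Multiply by $d_v(I)$ and sum over $v\notin\Sigma$. By \eqref{eq.mass} and the bound $\sum_vd_v(I)\le\eh(\m\mid I)\le\lambda(\m)\lambda^{d-1}$, we obtain
\begin{equation}\label{eq.blower}
\eh(\fb\mid I)\ge\bigl((Q-2N)(Q-M')-2\lambda(\m)\bigr)\lambda^{d-1}.
\end{equation}
In particular, $\fb$ is a proper ideal when $Q$ is large.

Next choose $c$ as in Lemma~\ref{lem.LS} for $\RV(\fb)$. For $f\in I^n$, the coordinates of $cf^{1/q}$ in a basis of $N_q$ lie in $\fb$. Hence $w(\fb)\le hw(\m)+\frac nqw(I)$ for all $w\in\RV(\fb)$. Multiplying by $d_w(\fb)$ and summing gives $\eh(\fb)\le h\eh(\m\mid\fb)+\frac nq\eh(I\mid\fb)$. By \eqref{eq.teissier},
\begin{equation}\label{eq.bupper}
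\lambda(\fb)\le h\lambda(\m)+\frac nq\lambda\le Q^2+1+h\lambda(\m).
\end{equation}

The required inequality follows from \eqref{eq.blower} and \eqref{eq.bupper} once $Q$ is large in terms of $d$, $\eh(R)$, $h$, $M$ and $\varepsilon$. Let $B$ be an integer that is at least the $d$-th power of the right side of \eqref{eq.bupper}. Then $w(\fb)\le\eh(\fb)\le B$ for all $w\in\RV(\fb)$, so $\m^B\subseteq\fb$.
\end{proof}

\section{Proof of Theorem A}

In this section $R$ is as in Theorem A, $i\in\{0,1\}$, and $\nu_i=\nu_i(R)$. We begin with the upper bound, following the method of \cite{MaSmirnov}.

\begin{proposition}\label{prop.upper}
We have $\kappa_i(R)\le\frac{d+i}2\nu_i$.
\end{proposition}

\begin{proof}
Let $J$ be primary, and let $Y$ be a log resolution with $J\cO_Y=\cO_Y(-Z)$. Put $D=\lceil tZ\rceil$, so that $J_t=H^0(Y,\cO_Y(-D))$.

The divisor $D-\lfloor t\rfloor Z$ takes only finitely many values. On the normalized blow-up of $J$, the divisor $-Z$ is ample, and higher direct images from $Y$ are supported in dimension at most $d-2$. Hence $h^j(Y,\cO_Y(-D))=O(t^{d-2})$ for $j>0$. By Riemann--Roch, up to $O(t^{d-2})$ we have
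\begin{align*}
d!\,\ell(R/J_t)&=d!\,\chi(\cO_D)=-(-D)^d+\frac d2K_{Y/X}\cdot(-D)^{d-1}\\
&=\eh(J)t^d+d\,t^{d-1}\sum_{v\in\RV(J)}d_v(J)\Bigl(\frac{a_v}2+\lceil tv(J)\rceil-tv(J)\Bigr).
\end{align*}
The periodic function $\lceil x\rceil-x$ has mean $1/2$. Testing on the ideals $\overline{J^n}$ therefore gives
\begin{equation}\label{eq.powers}
\kappa_i(R)\le\frac{d+i}2\,\lambda(J)^{1-d}\sum_{v\in\RV(J)}d_v(J)(a_v+i).
\end{equation}

We now choose $J$. Let $\fb$ be primary, and let $Y$ now be a log resolution with $\fb\cO_Y=\cO_Y(-Z)$. Let $\gamma>0$ be a rational number such that
\[
\Delta=K_{Y/X}+iE-\gamma Z
\]
is not effective. Then $\Delta\sim_\Q K_Y+\Gamma$ for a klt pair $(Y,\Gamma)$. Indeed, for small rational $\eta>0$ we can take $\Gamma$ to be the sum of $i(E-\eta Z)$ and a general effective $\Q$-divisor equivalent to $-(\gamma-i\eta)Z$.

By \cite[Theorem 1.2]{BCHM}, the log canonical ring of a klt pair that is projective and birational over $X$ is finitely generated. So for sufficiently divisible $n$, the ideal $J=H^0(Y,n\Delta)$ is primary and $J^l=H^0(Y,ln\Delta)$ for all $l$. By the uniqueness of Rees valuations \cite[\S10.1]{HS}, each $v\in\RV(J)$ is given by a component of $E$ and satisfies
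\[
v(J)=-nv(\Delta)=n\bigl(\gamma v(\fb)-a_v-i\bigr).
\]
The sum in \eqref{eq.powers} thus equals $\gamma\eh(\fb\mid J)-\eh(J)/n$, and \eqref{eq.teissier} gives
\[
\kappa_i(R)\le\frac{d+i}2\bigl(\gamma\lambda(\fb)-\lambda(J)/n\bigr).
\]
If $R$ is $i$-canonical, let $\gamma$ decrease to $c_i(\fb)$ and take the infimum over $\fb$. Otherwise every rational $\gamma>0$ is allowed, and $J\subseteq\fc_n$ gives $\lambda(J)/n\ge\vol_i(R)^{1/d}$. In that case let $\gamma\to0$.
\end{proof}

For the lower bound we specialize all ideals of $R$ to one large characteristic. Write $R$ as the localization at the origin of an affine domain $\cR$ that is smooth away from the origin and on which $mK$ is trivial. Choose a flat model $\cR_A$ over a finitely generated subring $A\subset k$.

After localizing $A$, we may assume that the geometric fibers are normal domains of dimension $d$ with the same two properties. We may also assume that they all have multiplicity $\eh(R)$ at the origin, and that one exponent $h$ works for all of them. In particular, they share the constant $C_0$.

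For each closed point $s\in\Spec A$, choose a valuation ring $O$ of $k$ that dominates $A_s$. Its residue field is algebraically closed. Let $R_s$ be the local ring at the origin of the fiber over this field.

\begin{lemma}\label{lem.specialize}
For every primary ideal $I\subset R$ there is a real ideal $I'$ of $R_s$ with $\eh(I')=\eh(I)$ and $\delta_i(I')\le\delta_i(I)$.
\end{lemma}

\begin{proof}
Let $\cR_O=\cR_A\otimes_AO$. For a primary ideal $J\subset R$, let $\spc(J)$ be the ideal of $R_s$ generated by the image of $J\cap\cR_O$. The $O$-module $\cR_O/(J\cap\cR_O)$ is finitely generated and torsion-free, hence free. So $\spc(J)$ has the same colength as $J$. Since $\spc(J)^l\subseteq\spc(J^l)$, we get $\eh(\spc(J))\ge\eh(J)$.

Let $L$ be a common multiple of the $v(I)$ for $v\in\RV(I)$. Put $n=L!$ and $J=\spc(I_n)$. Then $\eh(J)\ge n^d\eh(I)$, so there is $c\le1/n$ such that $I'=J^c$ has multiplicity $\eh(I)$.

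Let $0<t\le1$ and $j=\lceil tL\rceil$. Then $I_t=I_{j/L}$, so $(I_t)^{nL/j}\subseteq I_n$ and $\spc(I_t)^{nL/j}\subseteq J$. It follows that $\spc(I_t)\subseteq J_{j/(nL)}\subseteq I'_t$. Hence $\ell(R_s/I'_t)\le\ell(R/I_t)$ for all such $t$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem.family}
Let $B\ge1$ and $\varepsilon>0$. For every closed point $s$ in a dense open subset of $\Spec A$, there is $\tau$ such that the following hold.
\begin{enumerate}
\item If $R$ is $i$-canonical, then every primary ideal $\fb\supseteq\m^B$ of $R_s$ has a log resolution $Y$ of size at most $\tau$ such that, for all real ideals $I$,
\[
(K_{Y/X}+iE\mid I)\ge\nu_i\,\eh(\fb\mid I)/\lambda(\fb).
\]
\item Otherwise, $R_s$ has a log resolution $Y$ of size at most $\tau$ such that, for all real ideals $I$,
\[
(K_{Y/X}+iE\mid I)\ge(\nu_i-\varepsilon)\lambda(I)^{d-1}.
\]
\end{enumerate}
\end{lemma}

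\begin{proof}
(1) The proper ideals containing $\m^B$ are parametrized by a Hilbert scheme $\mathcal H$ of finite type over $A$. We apply resolution of singularities in characteristic zero, spreading out, and Noetherian induction on the generic fiber of $\mathcal H$. After localizing $A$, this covers $\mathcal H$ by the images of finitely many integral schemes $T$, of finite type and dominant over $A$, over which the universal ideal has a simultaneous log resolution. We may assume that the components of $E$ have geometrically irreducible fibers, and that there is a divisor $A_0\ge E$ supported on $E$ with $-A_0$ relatively ample.

Write $\fb\cO_Y=\cO_Y(-Z)$ on the fibers. The coefficients of $Z$ and $K_{Y/X}$ are constant along $T$, and so is $\eh(\fb)=-(-Z)^d$. Each $T$ has a $k$-point over the inclusion $A\subset k$, and this point corresponds to an ideal of $R$. By the definition of $\nu_i$, the inequality
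\[
K_{Y/X}+iE\ge\frac{\nu_i}{\lambda(\fb)}Z
\]
holds at that point, and hence at all geometric points of $T$. This gives the required estimate.

Now fix $s$. Pushing forward along the relative Frobenius over $T_s$ exhibits the sheaves $F_*\cO_Y(-D)$, $0\le D\le(p-1)E$, as the fibers of finitely many coherent sheaves. So a single large multiple of $A_0$ meets the conditions in the definition of size on all fibers.

(2) Choose $n$ with $\lambda(\fc_n)/n\le-\nu_i+\varepsilon$, and a log resolution with $\fc_n\cO_Y=\cO_Y(-Z)$. Then $K_{Y/X}+iE\ge-Z/n$. Spread out this one resolution as in (1), and apply \eqref{eq.teissier}.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition~\ref{prop.upper}, it remains to rule out the existence of a real number $\beta<\frac{d+i}2\nu_i$ and a sequence of primary ideals with $\lambda=\lambda(I)\to\infty$ and $\delta_i(I)\le\beta\lambda^{d-1}$. If they exist, then by Lemma~\ref{lem.specialize} each $R_s$ has such a sequence of real ideals.

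We first arrange that these real ideals are $M$-extremal, with $M>|\beta|$ independent of $s$. For $i=0$ this is automatic. Let $i=1$ and $0<\eta<1/2$. For large $\lambda$, Proposition~\ref{prop.crude}(2) gives $\delta(I^t)\ge-(C_0+1)\lambda^{d-1}$ for all $t\le1$. Hence some $t\in[1-\eta,1]$ satisfies
\[
\delta(I^t)\le\eta^{-1}(|\beta|+C_0+1)\lambda^{d-1}.
\]
For this $t$ we also have
\[
t\,\delta_1(I^t)=(d+1)\int_0^t\delta(I^x)\,dx\le\bigl(\beta+(d+1)(C_0+1)\eta\bigr)\lambda^{d-1}.
\]
Take $\eta$ small, replace $I$ by $I^t$, and increase $\beta$ slightly, keeping $\beta<\frac{d+1}2\nu_1$. The resulting $\beta$ and $M$ do not depend on $s$.

Fix $\varepsilon>0$, and let $B$ be given by Theorem~\ref{thm.approx}. This number is also independent of $s$. Choose $s$ as in Lemma~\ref{lem.family}, of residue characteristic $p\ge2(d+1)!$. We may take $p$ as large as we wish.

For each member $I$ of our sequence in $R_s$ with $\lambda$ large, there is a log resolution $Y$ of size at most $\tau$ such that
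\[
(K_{Y/X}+iE\mid I)\ge\bigl(\nu_i-\varepsilon(1+|\nu_i|)\bigr)\lambda^{d-1}.
\]
Indeed, if $R$ is $i$-canonical, apply Lemma~\ref{lem.family}(1) to the ideal $\fb$ of Theorem~\ref{thm.approx}. Otherwise use Lemma~\ref{lem.family}(2). Letting $\lambda\to\infty$ in Proposition~\ref{prop.frob}, we find
\[
\beta\ge\frac{d+i}2\Bigl(1-\frac1p\Bigr)\bigl(\nu_i-\varepsilon(1+|\nu_i|)\bigr)-\frac{2C_0}p .
\]
Now let $p\to\infty$ and then $\varepsilon\to0$. This gives $\beta\ge\frac{d+i}2\nu_i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.signs}]
If $R$ is not $i$-canonical, then $\nu_i<0$. If it is $i$-canonical and $a_v+i=0$ for some $v$, then $\nu_i=0$. If $R$ is klt, then $\nu_1>0$. If $R$ is terminal, then $a_v\ge1/m$ for all $v$. In that case $a_v\ge(a_v+1)/(m+1)$, so $\nu_0\ge\nu_1/(m+1)>0$. By Theorem A this proves (1) and (2), and (3) follows from (1).
\end{proof}

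The following examples show that Corollary~\ref{cor.signs}(3) is sharp.

\begin{example}\label{ex}
(1) The threefold quotient singularity $\frac1r(1,1,-1)$ is terminal, isolated and Cohen--Macaulay. Its embedding dimension is $r+4$, so its multiplicity is at least $r+2$. For $r\ge5$ the inequality $\eh(I)\le6\,\ell(R/I)$ therefore fails for $I=\m$, although it holds for all ideals of large colength.

(2) Let $R$ be the local ring at the vertex of the anticanonical cone over a smooth del Pezzo surface of degree $a\ge7$. It is canonical, and
\[
6\,\ell(R/\m^n)-\eh(\m^n)=(6-a)n<0
\]
for every $n$.
\end{example}

\section{Proof of Theorem C}

The proof uses the fact that in characteristic two the product of an element with itself is a Frobenius power. The same feature underlies the anisotropy theorem of Papadakis and Petrotou \cite{PP}.

\begin{proof}[Proof of Theorem C]
After completing, write $R=S/(f_1,\dots,f_c)$ with $S=k[[x_1,\dots,x_n]]$ and $d=\dim R=n-c$. By Fedder's criterion \cite{Fedder}, $f=f_1\cdots f_c$ does not lie in $(x_1^2,\dots,x_n^2)$. Flatness of Frobenius gives $J^{[2]}:g^2=(J:g)^{[2]}$ for any ideal $J\subseteq S$ and any $g\in S$. So
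\begin{equation}\label{eq.fedder}
g^2f\in J^{[2]}\ \Longrightarrow\ g\in J .
\end{equation}

It suffices to show that
\[
\ell(R[[T]]/I^2)\le2^{d+1}\ell(R[[T]]/I)
\]
for every ideal $I$ of finite colength, since iterating gives $\eh(I)\le(d+1)!\,\ell(R[[T]]/I)$. Passing to $T$-adic initial forms, we may assume that $I=\sum_jI_jT^j$. We view $I_0\subseteq I_1\subseteq\cdots$ as ideals of $S$ that contain $f_1,\dots,f_c$.

Order the subsets $\alpha\subseteq\{1,\dots,c\}$ as binary numbers. Write $f_\alpha=\prod_{l\in\alpha}f_l$, and let $\alpha'$ be the complement of $\alpha$. The ideals
\[
J_{\alpha,j}=\bigl(I_j^{[2]}+(f_\beta:\beta>\alpha)\bigr):f_\alpha
\]
contain $f_1,\dots,f_c$. They are the annihilators of the cyclic factors in a filtration of $S/I_j^{[2]}$, so
\begin{equation}\label{eq.total}
\sum_\alpha\ell(S/J_{\alpha,j})=2^n\ell(S/I_j).
\end{equation}

Let $g\in J_{\alpha,j}\cap J_{\alpha',l}$, and multiply the two relations that express these memberships. If $\beta\ge\alpha$ and $\gamma\ge\alpha'$, with at least one inequality strict, then $\beta$ and $\gamma$ intersect, so $f_\beta f_\gamma\in(f_1^2,\dots,f_c^2)$. Hence
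\[
g^2f\in\bigl(I_jI_l+(f_1,\dots,f_c)\bigr)^{[2]}.
\]
By \eqref{eq.fedder}, $gT^{j+l}\in I^2$.

For $N\gg0$, choose a basis of $R/\m^N$ adapted to both of the flags $J_{\alpha,\bullet}$ and $J_{\alpha',\bullet}$. If a basis element $g$ enters these flags at steps $j$ and $l$, then it contributes at most $j+l$ elements $gT^a$ to a spanning set of $R[[T]]/I^2$. Therefore
\[
\ell(R[[T]]/I^2)\le\sum_j\ell(S/J_{\alpha,j})+\sum_j\ell(S/J_{\alpha',j}).
\]
Averaging over the $2^c$ subsets $\alpha$ and using \eqref{eq.total} gives the bound $2^{n+1-c}\ell(R[[T]]/I)$, as required.
\end{proof}

\end{document}
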